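\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\num}{num}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\re}{Re}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}

\begin{document}

\title[Reciprocal phases and Brun--Titchmarsh]{On exponential sums with reciprocal phase\\ and the Brun--Titchmarsh inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a multiplicative function bounded by $1$, and let $t$ be a real number of arbitrary size. Suppose that
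\[
\Bigl\lvert \sum_{n\le x} f(n)e(t/n)\Bigr\rvert \ge \delta x,
\qquad (\log x)^{-1/1000}\le\delta\le 1/2.
\]
We prove that a small multiple of $t$ lies within $\delta^{-O(1)}x$ of an integer divisible by most primes up to $x$, and that $f$ resembles a twisted Dirichlet character. In particular, the sum with $f=\mu$ saves a power of $\log x$ uniformly in $t$. We deduce that in the Brun--Titchmarsh inequality the denominator $\log (y/q)$ may be replaced by $\log(y/q)+\eta\log\log(y/q)$ for large $y/q$, where $\eta>0$ is an absolute constant.
\end{abstract}

\maketitle

\section{Introduction}

In 1930 Titchmarsh \cite{Titchmarsh} used Brun's sieve to bound the number of primes in an arithmetic progression, and the search for the best form of his bound has accompanied sieve theory ever since. The modern versions take the shape
\begin{equation}\label{eqn:BT}
\pi(N+y;q,a)-\pi(N;q,a)\le \frac{2y}{\varphi(q)\,(\log (y/q)+\xi)}.
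\end{equation}
Montgomery and Vaughan \cite{MV73} proved \eqref{eqn:BT} with $\xi=0$ for all $y>q$. For $q=1$ and large $y$, Selberg \cite{Selberg} obtained $\xi=2.81$, and Ramar\'e and Schlage-Puchta \cite{RS} obtained $\xi=3.53$. Sharper bounds hold in various ranges where $N$ and $q$ are restricted in terms of $y$; see for example Iwaniec \cite{Iwaniec}.

Without such restrictions the factor $2$ is tied to the parity problem and to Siegel zeros \cite{Motohashi}. There remains the question of whether $\xi$ may be taken to tend to infinity with $y/q$. As far as we know this has been open even for $q=1$. In this paper we answer it affirmatively. We do not improve the factor $2$.

\medskip

Write $e(z)=\exp(2\pi i z)$. To make $\xi$ large one has to sieve an interval with moduli much larger than its length. The remainder terms then lead to sums
\begin{equation}\label{eqn:sum}
\sum_{n\le x} f(n)\, e(t/n)
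\end{equation}
in which $t$ records the position of the interval, and so is subject to no useful upper bound. Our main result describes the pairs $(f,t)$ for which such a sum can be large. We call a function \emph{$1$-bounded} if its values are complex numbers of modulus at most $1$. The letter $p$ always denotes a prime, and all implied constants are absolute.

\begin{theorem}\label{thm:inverse}
There are absolute constants $C$ and $x_0$ with the following property. Let $x\ge x_0$ and $(\log x)^{-1/1000}\le\delta\le 1/2$. Let $f$ be a $1$-bounded multiplicative function, let $t\in\R$, and suppose that
\begin{equation}\label{eqn:large}
\Bigl\lvert\sum_{n\le x} f(n)\, e(t/n)\Bigr\rvert\ge\delta x.
\end{equation}
Then there are integers $A$ and $v$, with $1\le v\le\delta^{-C}$, such that
\begin{equation}\label{eqn:tstructure}
\lvert vt-A\rvert\le\delta^{-C}x,
\qquad
\sum_{p\le x,\ p\nmid A}\frac1p\le C\log(1/\delta).
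\end{equation}
Moreover, there is a Dirichlet character $\chi$ modulo $v$ and a real number $\tau$, with $\lvert\tau\rvert\le\delta^{-C}$, such that
\begin{equation}\label{eqn:fstructure}
\sum_{p\le x}\frac{1-\re f(p)\overline{\chi}(p)p^{-i\tau}}{p}\le C\log(1/\delta).
\end{equation}
\end{theorem}

The M\"obius function satisfies \eqref{eqn:fstructure} only for very small $\delta$. We therefore obtain an analogue of Davenport's uniform estimate \cite{Davenport} for $\sum\mu(n)e(\alpha n)$.

\begin{corollary}\label{cor:mobius}
There is an absolute constant $0<\kappa<1$ such that
\[
\sum_{\substack{n\le x\\ (n,k)=1}}\mu(n)\,e(t/n)\ll\frac{x}{(\log 2x)^{\kappa}}
\]
for all $x\ge1$, all $t\in\R$ and all positive integers $k$.
\end{corollary}

Inserting this in Selberg's sieve gives the following.

\begin{theorem}\label{thm:sieve}
There is an absolute constant $\eta>0$ such that the following holds for all sufficiently large $y$. Remove from the integers of an interval $(N,N+y]$ one residue class modulo each prime $p\le y^{2/3}$. Then the number of integers that remain is at most
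\[
\frac{2y}{\log y+2\eta\log\log y}.
\]
\end{theorem}

\subsection{Differences from the classical range}
For $f=1$ and $f=\mu$ the sums \eqref{eqn:sum} were studied by Walfisz \cite{Walfisz}, whose work was refined by Liu \cite{Liu} and extended to more general coefficients by Suzuki \cite{Suzuki}. Their estimates rest on the method of Vinogradov and Korobov. They save more than we do, but they require $\log\lvert t\rvert$ to be smaller than about $(\log x)^{3/2}$. Allowing every $t$ raises two difficulties.
\begin{enumerate}
\item[(i)] The smoothness of $n\mapsto t/n$ is of no use. An integer $t$ amounts to an arbitrary compatible choice of one residue for each prime power. Kowalski and Soundararajan \cite{KS} proved equidistribution theorems for residues assembled by the Chinese Remainder Theorem, but they need at least two residues for many primes. Our substitute is that the points $(m,m\lfloor t/m\rfloor)$ with $m\le x$ lie in a square of side $x$, however large $t$ may be. We combine a two-dimensional form of Gallagher's larger sieve \cite{Gallagher}, in the manner of Helfgott and Venkatesh \cite{HV}, with Karatsuba's device of counting relations among reciprocals of primes \cite{Karatsuba}. This gives cancellation unless many of these points are collinear.
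\item[(ii)] There really are enormous values of $t$ for which no cancellation occurs, and the proof has to recognise them. They appear as the intercepts of lines containing many of our points. At first we have only poor bounds for these intercepts, and a second, bilinear, estimate is needed to reach \eqref{eqn:tstructure}.
\end{enumerate}

\subsection{Two Examples}
Let $v$ be a fixed odd prime. Let $A$ be an integer coprime to $v$ and divisible by every $n\le x$ with $v\nmid n$, and take $t=A/v$. For such $n$ we have $e(t/n)=e(A\overline n/v)$, where $\overline n$ is the inverse of $n$ modulo $v$. If $f$ is a primitive character modulo $v$, then \eqref{eqn:sum} has modulus asymptotic to $x/\sqrt v$. Thus both $v$ and $\chi$ are needed in Theorem~\ref{thm:inverse}.

Next choose an integer $t$ with $t\equiv(p-1)/2\pmod p$ for every prime $p\in(x/2,x]$, and divisible by every $n\le x$ other than these primes. For $f=\mu$, the values of \eqref{eqn:sum} at $t$ and at $0$ differ by $\gg x/\log x$. Hence Corollary~\ref{cor:mobius} is false for every $\kappa>1$, and a fixed power of $\log x$ is the right kind of saving. We have not tried to optimise $\kappa$.

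\subsection{Primes in Arithmetic Progressions}
Theorem~\ref{thm:sieve} places no condition on the residue classes, and so it yields \eqref{eqn:BT} with $\xi=\eta\log\log(y/q)$ for all moduli at once.

\begin{theorem}\label{thm:BT}
There are absolute constants $\eta>0$ and $z_0$ such that
\[
\pi(N+y;q,a)-\pi(N;q,a)\le\frac{2y}{\varphi(q)\,\bigl(\log(y/q)+\eta\log\log(y/q)\bigr)}
\]
whenever $N\ge0$, $(a,q)=1$ and $y/q\ge z_0$.
\end{theorem}
\begin{proof}
Put $z=y/q$. Consider the integers $j$ for which $a+qj$ is a prime in $(N,N+y]$ exceeding $z^{2/3}$. They lie in an interval of length $z$, and they avoid one class modulo each prime $p\le z^{2/3}$ with $p\nmid q$. For each prime $p\le z^{2/3}$ dividing $q$, in turn, discard the least populated class modulo $p$. This retains a proportion at least $\varphi(q)/q$ of the $j$. By Theorem~\ref{thm:sieve}, the number of primes to be counted is at most
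\[
\frac{q}{\varphi(q)}\cdot\frac{2z}{\log z+2\eta\log\log z}+z^{2/3}.
\]
For large $z$ the last term is absorbed on replacing $2\eta$ by $\eta$.
\end{proof}

\section{Mean values and bilinear forms}\label{sec:tools}

We use freely the prime number theorem with its classical error term, the inequality \eqref{eqn:BT} with $\xi=0$, and the standard sieve bound
\begin{equation}\label{eqn:brun}
\#\{n\le x: n \text{ has no prime factor in } (Z,Z^K]\}\ll x/K,
\end{equation}
valid for $2\le Z\le Z^K\le x$. We also need Hal\'asz's theorem, in the quantitative form due to Montgomery and Tenenbaum; see \cite[Section 1]{GS}.

\begin{theorem}\label{thm:halasz}
Let $h$ be a $1$-bounded multiplicative function, let $X\ge3$ and $T\ge1$, and put
\[
M=\min_{\lvert\tau\rvert\le2T}\ \sum_{p\le X}\frac{1-\re h(p)p^{-i\tau}}{p}.
\]
Then
\[
\frac1X\Bigl\lvert\sum_{n\le X}h(n)\Bigr\rvert\ll(1+M)\exp(-M)+T^{-1/2}+\frac{\log\log X}{\log X}.
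\]
\end{theorem}

The next result is the one-dimensional case of the double large sieve of Bombieri and Iwaniec \cite[Lemma 2.4]{BI}.

\begin{theorem}\label{thm:dls}
Let $(\xi_i)$ and $(\zeta_j)$ be finite real sequences with $\lvert\xi_i\rvert\le X$ and $\lvert\zeta_j\rvert\le Z$. Let $N_1$ be the number of pairs $(i,i')$ with $\lvert\xi_i-\xi_{i'}\rvert\le1/Z$, and $N_2$ the number of pairs $(j,j')$ with $\lvert\zeta_j-\zeta_{j'}\rvert\le1/X$. Then, for $1$-bounded coefficients $\gamma_i$ and $\gamma'_j$,
\[
\Bigl\lvert\sum_{i,j}\gamma_i\gamma'_j\,e(\xi_i\zeta_j)\Bigr\rvert^2\ll(1+XZ)N_1N_2.
\]
\end{theorem}

\begin{lemma}\label{lem:bilinear}
Let $P$, $P'$ be sufficiently large. Let $a$ and $d\ge1$ be coprime integers, let $T\in\R$, and put $U=1+\lvert T\rvert$. Suppose $dU\le\min(P,P')^{1/10}$. Then, for $1$-bounded coefficients $\gamma_p$ and $\gamma'_{p'}$ indexed by the primes $p\in(P,2P]$ and $p'\in(P',2P']$,
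\[
\sum_{p,p'}\gamma_p\gamma'_{p'}\,
e\Bigl(\frac{a\,\overline{pp'}}{d}+\frac{TPP'}{pp'}\Bigr)
\ll\min\bigl(d^{-1/3},\,d^2U^{-1/2}\bigr)\frac{PP'}{\log P\log P'},
\]
where the bar denotes inversion modulo $d$.
\end{lemma}
\begin{proof}
Divide each of the two ranges into $J=\lceil dU\rceil$ equal intervals. On a product of two such intervals $TPP'/(pp')$ is constant up to $O(1/d)$, and this error is acceptable for the first bound. What remains on each product is, up to a unimodular factor, a form $\sum x_ux'_{u'}e(auu'/d)$ over reduced residues $u$, $u'$ modulo $d$. By \eqref{eqn:BT},
\[
x_u\ll\frac{P}{J\varphi(d)\log P},\qquad x'_{u'}\ll\frac{P'}{J\varphi(d)\log P'}.
\]
The $d\times d$ matrix with entries $e(auu'/d)$ has operator norm $\sqrt d$. Summing over the $J^2$ products, and using $\sqrt d/\varphi(d)\ll d^{-1/3}$, we obtain the first bound.

For the second we may suppose $\lvert T\rvert\ge1$. Fix the classes of $p$ and $p'$ modulo $d$, and apply Theorem~\ref{thm:dls} to the sequences $P/p$ and $TP'/p'$, with $X=1$ and $Z=\lvert T\rvert$. The two primes of a pair counted by $N_1$ differ by at most $4P/\lvert T\rvert$, so \eqref{eqn:BT} gives $N_1\ll\lvert T\rvert^{-1}(P/\log P)^2$. The same holds for $N_2$ with $P'$ in place of $P$. There are at most $d^2$ pairs of classes, and the second bound follows.
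\end{proof}

\section{Extracting four prime factors}\label{sec:factor}

From here to the end of Section~\ref{sec:proof} we fix $x$, $\delta$, $f$ and $t$ as in Theorem~\ref{thm:inverse}. Decreasing $\delta$ preserves \eqref{eqn:large}. So, after enlarging $C$ and $x_0$, we may suppose that $\delta$ is smaller than any absolute constant we please. Put
\[
L=\log x,\qquad Y=\exp(L^{3/4}),\qquad K=\delta^{-2},
\]
and
\[
Z_1=\exp(L^{1/5}),\qquad Z_2=Z_1^K,\qquad Z_3=x^{1/(10K^2)},\qquad Z_4=Z_3^K.
\]
The four intervals $I_j=(Z_j,Z_j^K]$ are disjoint. Indeed, as $\delta\ge L^{-1/1000}$,
\begin{equation}\label{eqn:ranges}
I_1\cup I_2\subset\bigl(\exp(L^{1/5}),\exp(L^{1/4})\bigr],\qquad
I_3\cup I_4\subset\bigl(\exp(L^{9/10}),x^{1/10}\bigr].
\end{equation}
Divide each $I_j$ into intervals $(P,P^+]$ with $1+\delta^2\le P^+/P\le1+3\delta^2$, which we call \emph{boxes}. By the prime number theorem, each box contains $\asymp\delta^2P/\log P$ primes.

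We split off from $n$ one prime in each $I_j$. This is a familiar way to remove multiplicative coefficients; compare \cite{MV77} and \cite{MR}.

\begin{lemma}\label{lem:cell}
There are boxes $(P_j,P_j^+]\subset I_j$, for $1\le j\le4$, with the following property. Let $\cB_j$ be the set of primes in the $j$-th box, and put $R=x/(P_1^+P_2^+P_3^+P_4^+)$. Let $\rho(r)=f(r)$ if $r$ has no prime factor in $\bigcup_j(Z_j,P_j^+]$, and let $\rho(r)=0$ otherwise. Choose
\[
b\in\cB_1,\qquad q\in\cB_2,\qquad p\in\cB_3,\qquad p'\in\cB_4,\qquad r\in[1,R]\cap\Z
\]
independently and uniformly at random. Then
\begin{equation}\label{eqn:cell}
\Bigl\lvert\E\, f(b)f(q)f(p)f(p')\rho(r)\,e\Bigl(\frac{t}{bqpp'r}\Bigr)\Bigr\rvert\ge\delta^2.
\end{equation}
\end{lemma}
\begin{proof}
To each quadruple of boxes attach the set of products $bqpp'r$ as above in which $r$ has no prime factor in $\bigcup_j(Z_j,P_j^+]$. In such a product the four primes are the least prime factors in $I_1,\dots,I_4$. Hence the representation is unique, and the sets attached to different quadruples are disjoint subsets of $[1,x]$. An integer $n\le x$ lying in none of them has one of the following properties:
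\begin{itemize}
\item it has no prime factor in some $I_j$;
\item it is divisible by a product of two primes, possibly equal, from one box;
\item it exceeds $x(1+3\delta^2)^{-4}$.
\end{itemize}
Each property accounts for $O(\delta^2x)$ integers. For the first this is \eqref{eqn:brun}. For the second, note that $\sum1/p$ is $O(\delta^2L^{-1/5})$ over one box and $O(\log K)$ over all of them. The third is clear.

By \eqref{eqn:large}, the moduli of the sums of $f(n)e(t/n)$ over our sets add up to at least $\delta x/2$. On the other hand, the sum of $R\prod_j\#\cB_j$ over all quadruples is at most $x\prod_j\sum_{p\in I_j}1/p\ll x(\log K)^4$. As $\delta$ is small, some quadruple satisfies \eqref{eqn:cell}.
\end{proof}

We fix these boxes, and $\E$ and $\PP$ refer to this random choice. Note that $\rho$ is multiplicative and that $R\ge x^{3/5}$. Write
\[
m=pp'r,\qquad Q=P_2.
\]
Then $1\le m\le x$ and $Q/L\le\#\cB_2\le Q$. An integer $m_0\le x$ has at most $10K^2$ prime factors exceeding $Z_3$. Therefore
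\[
\PP(m=m_0)\le\frac{100K^4}{\#\cB_3\cdot\#\cB_4\cdot\lfloor R\rfloor}\le\frac{L^3P_1^+P_2^+}{x},
\]
and by \eqref{eqn:ranges} we have
\begin{equation}\label{eqn:spread}
\PP(m=m_0)\le Y/x.
\end{equation}
We shall appeal several times to the following consequence of $Q\ge\exp(L^{1/5})$.

\begin{lemma}\label{lem:few}
A non-zero integer of absolute value at most $x^3$ is divisible by at most $L$ primes of $\cB_2$.
\end{lemma}

\section{Rich lines and their centres}\label{sec:lines}

For a rational number $c$ we write $c=\num(c)/\den(c)$ in lowest terms, with $\den(c)\ge1$. In particular $\num(0)=0$ and $\den(0)=1$. Let
\[
\theta(m)=\lfloor t/m\rfloor,\qquad \Pi(m)=\bigl(m,\ m\theta(m)\bigr).
\]
The points $\Pi(m)$ have integer coordinates and lie in $[1,x]\times(t-x,t]$. We call a line $\cL\subset\R^2$ \emph{rich} if $\PP(\Pi(m)\in\cL)\ge1/Y$. By \eqref{eqn:spread} a rich line contains at least $x/Y^2$ of the points $\Pi(m)$. It is therefore not vertical, and it meets the vertical axis at a point $(0,c)$ with $c$ rational. We call $c$ its \emph{centre}.

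\begin{lemma}\label{lem:rich}
Let $\cL$ be a rich line with centre $c$ and slope $w/v$ in lowest terms, where $v\ge1$. Then $v\le Y^3$ and $\lvert t-c\rvert\le Y^3x$. If $\Pi(m)\in\cL$ then
\begin{equation}\label{eqn:online}
vc=m\,\bigl(v\theta(m)-w\bigr).
\end{equation}
In particular $\den(c)\mid v$.
\end{lemma}
\begin{proof}
Two integer points of $\cL$ differ by an integer multiple of $(v,w)$. At least $x/Y^2$ of them lie in a square of side $x$, so $v\le2Y^2$ and $\lvert w\rvert\le2Y^2$. The condition $\Pi(m)\in\cL$ reads $m\theta(m)=c+mw/v$. This gives \eqref{eqn:online}, and also $\lvert t-c\rvert\le x+2Y^2x$.
\end{proof}

\begin{lemma}\label{lem:overlap}
The following hold.
\begin{enumerate}
\item[(i)] The probability that $\Pi(m)$ lies on more than one rich line is at most $x^{-1/2}$.
\item[(ii)] If $c\ne c'$ are centres of rich lines, then at most $L$ primes of $\cB_2$ divide both $\num(c)$ and $\num(c')$.
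\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eqn:spread}, the point $\Pi(m)$ lies on two given distinct lines with probability at most $Y/x$. If there were $J=\lceil2Y\rceil$ rich lines, their union would have probability at least $J/Y-J^2Y/x>1$. So there are fewer, and the probability in (i) is at most $J^2Y/x\le x^{-1/2}$.

A prime as in (ii) divides the non-zero integer $\den(c)\den(c')(c-c')$. By Lemma~\ref{lem:rich} this has absolute value at most $2Y^9x$, so Lemma~\ref{lem:few} applies.
\end{proof}

\section{Cancellation on minor pairs}\label{sec:minor}

We say that the pair $(q,m)$ is \emph{major} if $\Pi(m)$ lies on a rich line whose centre $c$ satisfies $q\mid\num(c)$. Otherwise we say that it is \emph{minor}. On most minor pairs the average over $b$ alone already cancels.

\begin{proposition}\label{prop:minor}
We have
\[
\E\ \one_{(q,m)\ \mathrm{minor}}\cdot
\Bigl\lvert\frac{1}{\#\cB_1}\sum_{b\in\cB_1}f(b)\,e\Bigl(\frac{t}{bqm}\Bigr)\Bigr\rvert\ll L^{-1/250}.
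\]
\end{proposition}

We postpone the proof, and first use the proposition to single out one centre.

\begin{corollary}\label{cor:centre}
There are primes $b\in\cB_1$, $q\in\cB_2$ and a rational number $c$, with $\lvert t-c\rvert\le Y^3x$, such that
\begin{equation}\label{eqn:centre}
\Bigl\lvert\sum_{\substack{r\le R\\ \den(c/r)\le Y^3}}\rho(r)S_r\Bigr\rvert\ge\frac{\delta^2R}{4},
\end{equation}
where
\[
S_r=\frac{1}{\#\cB_3\cdot\#\cB_4}
\sum_{\substack{p\in\cB_3\\ p\mid\num(c)}}\ \sum_{\substack{p'\in\cB_4\\ p'\mid\num(c)}}
f(p)f(p')\,e\Bigl(\frac{t}{bqpp'r}\Bigr).
\]
\end{corollary}
\begin{proof}
Call the centre of a rich line \emph{popular} if its numerator is divisible by at least $\delta^3\#\cB_2$ primes of $\cB_2$. If there were $J=\lceil2\delta^{-3}\rceil$ distinct popular centres, Lemma~\ref{lem:overlap}(ii) would give $\#\cB_2\ge2\#\cB_2-J^2L$, which is false. So there are fewer, and at most $J^2L$ primes of $\cB_2$ divide the numerators of two of them. If $q$ divides the numerator of exactly one popular centre, we denote that centre by $c_q$. Let $\cS$ be the event
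\[
c_q\ \text{is defined},\qquad pp'\mid\num(c_q),\qquad\den(c_q/r)\le Y^3.
\]
It does not involve $b$.

We claim that the probability that $(q,m)$ is major and $\cS$ fails is $O(\delta^3)$. By Lemma~\ref{lem:overlap}(i) and the previous paragraph, we may ignore the cases where $\Pi(m)$ lies on two rich lines, or where $q$ divides the numerators of two popular centres. Suppose then that $\Pi(m)$ lies on exactly one rich line, with centre $c$. If $c$ is not popular then, given $m$, the pair $(q,m)$ is major with probability at most $\delta^3$. If $c$ is popular and $(q,m)$ is major, then $c=c_q$. By Lemma~\ref{lem:rich} there is some $v\le Y^3$ such that $vc$ is an integer divisible by $m=pp'r$. Thus $\den(c/r)\le Y^3$. As $p$ and $p'$ exceed $Y^3$, they both divide $\num(c)$. So $\cS$ holds, and the claim is proved.

Now average first over $b$ in \eqref{eqn:cell}. By the claim and Proposition~\ref{prop:minor}, the complement of $\cS$ contributes $O(\delta^3+L^{-1/250})=O(\delta^3)$. The contribution of $\cS$ therefore has modulus at least $\delta^2/2$. The corollary follows on fixing suitable values of $b$ and $q$ and taking $c=c_q$.
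\end{proof}

\subsection{Proof of Proposition~\ref{prop:minor}}

Partition $\cB_1$ into sets $G$ with $L^{2/5}\le\#G\le3L^{2/5}$. It suffices to prove the estimate with one such $G$ in place of $\cB_1$. Put
\[
W=\prod_{b\in G}b,\qquad F_q(u)=\frac{1}{\#G}\sum_{b\in G}f(b)\,e\Bigl(\frac{u}{bq}\Bigr).
\]
Then $F_q$ has period $Wq$, and $\log W\le3L^{13/20}$ by \eqref{eqn:ranges}. Since $F_q(t/m)=F_q(\theta(m))+O(1/Q)$, it is enough to show that
\begin{equation}\label{eqn:goal}
\PP\bigl((q,m)\text{ is minor and }\lvert F_q(\theta(m))\rvert\ge L^{-1/250}\bigr)\ll1/L.
\end{equation}
For a class $a$ modulo $W$, let $\Lambda(q,a)$ be the set of classes $u$ modulo $Wq$ such that $u\equiv a\pmod W$ and $\lvert F_q(u)\rvert\ge L^{-1/250}$. We show that $\Lambda(q,a)$ is usually small, and then that $\theta(m)$ cannot concentrate on so small a set.

\begin{lemma}\label{lem:list}
For all $q\in\cB_2$ outside a set of probability $O(1/L)$, we have $\#\Lambda(q,a)\le2Q^{1/5}$ for every $a$.
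\end{lemma}
\begin{proof}
Let $k=\lceil10\log Q/\log L\rceil$. Then $k\le11\log Q/\log L\le L^{1/4}$. Let $\sigma_q$ be the proportion of tuples $(b_1,\dots,b_{2k})\in G^{2k}$ for which $q$ divides
\begin{equation}\label{eqn:relation}
\frac{W}{b_1}+\dots+\frac{W}{b_k}-\frac{W}{b_{k+1}}-\dots-\frac{W}{b_{2k}}.
\end{equation}
By orthogonality,
\begin{equation}\label{eqn:moment}
\sum_{j\bmod q}\lvert F_q(a+Wj)\rvert^{2k}\le q\sigma_q.
\end{equation}
If some prime occurs exactly once in the tuple, then \eqref{eqn:relation} is not divisible by that prime, and so is non-zero. A tuple for which \eqref{eqn:relation} vanishes thus has at most $k$ distinct entries. The proportion of such tuples is at most
\[
\binom{\#G}{k}\frac{k^{2k}}{(\#G)^{2k}}\le\Bigl(\frac{3k}{\#G}\Bigr)^k\le L^{-k/10}\le\frac1Q.
\]
For every other tuple, \eqref{eqn:relation} is a non-zero integer of absolute value at most $kW\le x$, and Lemma~\ref{lem:few} applies. Hence $\sum_{q\in\cB_2}\sigma_q\le1+L$. It follows that $\sigma_q\le Q^{-9/10}$ outside a set of probability at most $2L^2Q^{-1/10}$, which is $O(1/L)$. For the remaining $q$, \eqref{eqn:moment} gives
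\[
\#\Lambda(q,a)\le L^{k/125}\,q\sigma_q\le Q^{11/125}\cdot2Q^{1/10}\le2Q^{1/5}.\qedhere
\]
\end{proof}

The classes $a$ with $\PP(\theta(m)\equiv a\bmod W)<1/(LW)$ have total probability at most $1/L$, and may be ignored in \eqref{eqn:goal}. Fix any other class $a$, and let $\PP_a$ be the distribution of $m$ conditioned on $\theta(m)\equiv a\pmod W$. Thus $\PP_a\le LW\cdot\PP$. For $q\in\cB_2$ and a class $u$ modulo $Wq$ put
\[
\nu(q,u)=\PP_a\bigl(\theta(m)\equiv u\bmod Wq,\text{ and }(q,m)\text{ is minor}\bigr).
\]

\begin{lemma}\label{lem:triples}
We have $\displaystyle\sum_{q\in\cB_2}\sum_{u}\nu(q,u)^3\le2L$.
\end{lemma}
\begin{proof}
Choose $m_1$, $m_2$, $m_3$ independently according to $\PP_a$, and write $\theta_i=\theta(m_i)$ and $\Pi_i=\Pi(m_i)$. The sum in the lemma is at most the expected number of $q\in\cB_2$ for which
\begin{equation}\label{eqn:collision}
\theta_1\equiv\theta_2\equiv\theta_3\pmod q\qquad\text{and}\qquad(q,m_1)\text{ is minor}.
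\end{equation}
The probability that $m_1=m_2$ is at most $LWY/x$, by \eqref{eqn:spread}. The probability that $m_1\ne m_2$, and that the line through $\Pi_1$ and $\Pi_2$ is not rich but contains $\Pi_3$, is at most $LW/Y$. These two events contribute at most
\[
QLW\,(Y/x+1/Y)\le1
\]
to the expectation, because $\log(QLW)\ll L^{13/20}$. We show that in every other case at most $L$ primes satisfy \eqref{eqn:collision}.

Suppose first that $\Pi_1$, $\Pi_2$, $\Pi_3$ are not collinear. Then
\[
(m_2-m_1)(m_3\theta_3-m_1\theta_1)-(m_3-m_1)(m_2\theta_2-m_1\theta_1)
\]
is a non-zero integer. Its absolute value is at most $2x^2$, as the three points lie in a square of side $x$. It is divisible by every $q$ satisfying \eqref{eqn:collision}, so we may apply Lemma~\ref{lem:few}.

In the remaining case $m_1\ne m_2$, and $\Pi_1$, $\Pi_2$ lie on a rich line, say with centre $c$ and slope $w/v$. From \eqref{eqn:online} we obtain
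\[
\num(c)\cdot\frac{v}{\den(c)}\cdot(m_2-m_1)=v\,m_1m_2\,(\theta_1-\theta_2).
\]
A prime $q$ satisfying \eqref{eqn:collision} divides the right-hand side. It does not divide $\num(c)$, since $(q,m_1)$ is minor. Hence it divides the non-zero integer $v(m_2-m_1)$, whose absolute value is at most $Y^3x$. Again Lemma~\ref{lem:few} applies.
\end{proof}

Let $\sum'$ denote summation over the primes $q\in\cB_2$ that are not excluded in Lemma~\ref{lem:list}. By H\"older's inequality and the two lemmas,
\[
\frac{1}{\#\cB_2}\ \sideset{}{'}\sum_{q}\ \sum_{u\in\Lambda(q,a)}\nu(q,u)
\le\Bigl(\frac{2L}{\#\cB_2}\Bigr)^{1/3}\bigl(2Q^{1/5}\bigr)^{2/3}
\ll L^{2/3}Q^{-1/5}\ll\frac1L.
\]
Averaging over $a$ gives \eqref{eqn:goal}, and the proposition is proved.

\section{Proof of Theorem~\ref{thm:inverse}}\label{sec:proof}

Let $b$, $q$, $c$ be as in Corollary~\ref{cor:centre}, and put
\[
\beta=t-c,\qquad d_r=\den\bigl(c/(bqr)\bigr).
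\]
So far our bounds for $\beta/x$ and $d_r$ are powers of $Y$. The next lemma replaces them by powers of $1/\delta$.

\begin{lemma}\label{lem:small}
We have $\lvert\beta\rvert\le\delta^{-98}x$. Moreover, there are positive integers $d\le\delta^{-21}$ and $\ell$, with $x/16\le\ell R\le x$, such that
\begin{equation}\label{eqn:small}
\Bigl\lvert\sum_{\substack{\delta^3R<r\le R\\ \den(c/(\ell r))=d}}\rho(r)\,e\Bigl(\frac{t}{\ell r}\Bigr)\Bigr\rvert\ge\delta^{24}R.
\end{equation}
\end{lemma}
\begin{proof}
The terms of \eqref{eqn:centre} with $r\le\delta^3R$ contribute at most $\delta^3R$. Consider any other term with $\rho(r)\ne0$, and write $c/(bqr)=a/d_r$. Then $d_r\le bqY^3\le Y^4$. The primes $p$, $p'$ occurring in $S_r$ divide $\num(c)$. They do not divide $bqr$, because $\rho(r)\ne0$. Hence $pp'\mid a$, and so
\begin{equation}\label{eqn:sameden}
\den\bigl(c/(bqpp'r)\bigr)=d_r.
\end{equation}
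It also follows that
\[
e\Bigl(\frac{t}{bqpp'r}\Bigr)=e\Bigl(\frac{a\,\overline{pp'}}{d_r}+\frac{T_rP_3P_4}{pp'}\Bigr),
\qquad T_r=\frac{\beta}{bqrP_3P_4}.
\]
As $\delta^3x/16\le bqrP_3P_4\le x$, we have $\lvert\beta\rvert/x\le\lvert T_r\rvert\le Y^4$. In view of \eqref{eqn:ranges} we may apply Lemma~\ref{lem:bilinear}, which gives
\[
S_r\ll\delta^{-4}\min\bigl(d_r^{-1/3},\ d_r^2(1+\lvert\beta\rvert/x)^{-1/2}\bigr).
\]
If $d_r>\delta^{-21}$ then $S_r\ll\delta^3$. If $\lvert\beta\rvert>\delta^{-98}x$ then the same bound holds for $d_r\le\delta^{-21}$, contradicting \eqref{eqn:centre}. This proves the first assertion.

We also see that the terms of \eqref{eqn:centre} with $r>\delta^3R$ and $d_r\le\delta^{-21}$ have a sum of modulus at least $\delta^2R/8$. For these terms the condition $\den(c/r)\le Y^3$ is automatic, as $\den(c/r)\mid d_r$. By the pigeonhole principle we may fix the value $d$ of $d_r$, and then the primes $p$, $p'$ dividing $\num(c)$, so that
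\[
\Bigl\lvert\sum_{\substack{\delta^3R<r\le R\\ d_r=d}}\rho(r)\,e\Bigl(\frac{t}{bqpp'r}\Bigr)\Bigr\rvert\ge\frac{\delta^{23}R}{8}.
\]
Taking $\ell=bqpp'$ and using \eqref{eqn:sameden} we obtain \eqref{eqn:small}.
\end{proof}

The sum in \eqref{eqn:small} is not empty, so $B=dc/\ell$ is an integer. We prove the theorem with
\[
v=d,\qquad A=dc=\ell B.
\]
By Lemma~\ref{lem:small} we have $\lvert vt-A\rvert=d\lvert\beta\rvert\le\delta^{-119}x$.

Write $B=B_0B_1$, where $B_0\ge1$ is composed of primes dividing $d$, and $(B_1,d)=1$. If $B=0$ then $d=1$, and we take $B_0=1$, $B_1=0$. The condition $\den(c/(\ell r))=d$ says that $B/r$ is an integer coprime to $d$. Equivalently, $r=B_0n$ with $n\mid B_1$. For such $r$ we have
\[
\rho(r)\,e\Bigl(\frac{t}{\ell r}\Bigr)
=\rho(B_0)\,\rho(n)\,e\Bigl(\frac{B_1\overline n}{d}\Bigr)\,e\Bigl(\frac{\beta}{\ell B_0n}\Bigr).
\]
Let $g(n)=\rho(n)$ if $n\mid B_1$, and $g(n)=0$ otherwise. This is a $1$-bounded multiplicative function, supported on integers coprime to $d$. The total variation of $e(\beta/(\ell r))$ on $\delta^3R\le r\le R$ is $O(\delta^{-101})$. Partial summation in \eqref{eqn:small} therefore gives some $X\le R$ with
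\[
\Bigl\lvert\sum_{n\le X}g(n)\,e(B_1\overline n/d)\Bigr\rvert\gg\delta^{125}R.
\]
In particular $X\gg\delta^{125}R$, so $X\ge x^{1/2}$. On the reduced residues modulo $d$, the function $n\mapsto e(B_1\overline n/d)$ is a linear combination of at most $d$ characters with $1$-bounded coefficients. Thus some character $\chi$ modulo $d$ satisfies
\[
\Bigl\lvert\sum_{n\le X}g(n)\overline\chi(n)\Bigr\rvert\gg\delta^{146}X.
\]
We apply Theorem~\ref{thm:halasz} to $g\overline\chi$ with $T=\delta^{-300}$. The last two terms there are $O(\delta^{150})$, and so $M\ll\log(1/\delta)$. The primes in $(X,x]$ have bounded sum of reciprocals. Hence there is some $\tau$ with $\lvert\tau\rvert\le2\delta^{-300}$ and
\begin{equation}\label{eqn:gclose}
\sum_{p\le x}\frac{1-\re g(p)\overline\chi(p)p^{-i\tau}}{p}\ll\log(1/\delta).
\end{equation}
All the terms of this sum are non-negative. If $p\nmid A$ then $g(p)=0$ and the term equals $1/p$, which gives \eqref{eqn:tstructure}. Finally, $g(p)$ is always either $f(p)$ or $0$. So each term of \eqref{eqn:fstructure} is at most twice the corresponding term of \eqref{eqn:gclose}. Theorem~\ref{thm:inverse} follows.

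\subsection{Proof of Corollary~\ref{cor:mobius}}
We may suppose that $x$ is large. Let $f(n)=\mu(n)$ if $(n,k)=1$, and $f(n)=0$ otherwise. Put $\kappa=\min(1/1000,1/(5C))$, and suppose that \eqref{eqn:large} holds with $\delta=L^{-\kappa}$. Let $v$, $\chi$, $\tau$ be as in Theorem~\ref{thm:inverse}. As $f(p)\in\{0,-1\}$, we have $1-\re f(p)z\ge(1+\re z)/2$ whenever $\lvert z\rvert\le1$. So \eqref{eqn:fstructure} gives
\[
2C\log(1/\delta)\ge\sum_{p\le x}\frac{1+\re\overline\chi(p)p^{-i\tau}}{p}
=\log\log x+\log\lvert L(s,\overline\chi)\rvert+O(1),
\]
where $s=1+1/\log x+i\tau$ and $L(s,\overline\chi)$ is the Dirichlet $L$-function. The classical zero-free region, together with the effective bound for an exceptional zero, gives the crude estimate $1/L(s,\overline\chi)\ll v(\lvert\tau\rvert+2)$; see \cite[Theorems 6.7 and 11.4, Corollary 11.12]{MVbook}. Hence
\[
\log\log x\le4C\log(1/\delta)+O(1)\le\tfrac45\log\log x+O(1),
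\]
which is impossible for large $x$.

\section{Proof of Theorem~\ref{thm:sieve}}

By the Chinese Remainder Theorem we may translate the interval so that every class removed is the zero class. Let $S$ be the number of integers that remain. With $\kappa$ as in Corollary~\ref{cor:mobius}, put
\[
D=y^{1/2}(\log y)^{\kappa/4}.
\]
Let $\lambda_d=\mu(d)\log(D/d)$ for $d\le D$, and $\lambda_d=0$ for $d>D$. These weights satisfy
\begin{equation}\label{eqn:graham}
V:=\sum_{d_1,d_2}\frac{\lambda_{d_1}\lambda_{d_2}}{[d_1,d_2]}=\log D+O(1).
\end{equation}
Indeed, Graham \cite{Graham} proved that $\sum_{n\le X}(\sum_{d\mid n}\lambda_d)^2=X\log D+O(X)$ for $X\ge D$, and we may let $X\to\infty$. We also have the trivial bound $\sum_{j\mid d}\lvert\lambda_d\rvert\le D/j$ for each $j\ge1$, the sum being over the multiples $d$ of $j$.

\begin{lemma}\label{lem:remainder}
Uniformly for $t\in\R$,
\[
\sum_{d_1,d_2}\lambda_{d_1}\lambda_{d_2}\,e\Bigl(\frac{t}{[d_1,d_2]}\Bigr)\ll\frac{y}{(\log y)^{\kappa/2}}.
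\]
\end{lemma}
\begin{proof}
Only squarefree $d_1$, $d_2$ contribute. Write $d_1=jn$ with $j=(d_1,d_2)$. Then $(n,d_2)=1$ and $[d_1,d_2]=nd_2$, so the sum equals
\[
\sum_{j\le D}\mu(j)\sum_{\substack{d_2\le D\\ j\mid d_2}}\lambda_{d_2}
\sum_{\substack{n\le D/j\\ (n,d_2)=1}}\mu(n)\log\Bigl(\frac{D}{jn}\Bigr)\,e\Bigl(\frac{t/d_2}{n}\Bigr).
\]
By Corollary~\ref{cor:mobius} and partial summation, the innermost sum is $O((D/j)(\log(2D/j))^{-\kappa})$. The whole is therefore
\[
\ll D^2\sum_{j\le D}j^{-2}\bigl(\log(2D/j)\bigr)^{-\kappa}\ll D^2(\log D)^{-\kappa}\ll y(\log y)^{-\kappa/2}.\qedhere
\]
\end{proof}

Let $\psi(z)=z-\lfloor z\rfloor-1/2$, and put
\[
E(t)=\sum_{d_1,d_2}\lambda_{d_1}\lambda_{d_2}\,\psi\Bigl(\frac{t}{[d_1,d_2]}\Bigr).
\]
As $D\le y^{2/3}$, every integer $n$ counted by $S$ has $\sum_{d\mid n}\lambda_d=\log D$. Hence, for every $u\ge0$,
\begin{equation}\label{eqn:selberg}
\begin{split}
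S(\log D)^2&\le\sum_{N-u<n\le N+y+u}\Bigl(\sum_{d\mid n}\lambda_d\Bigr)^2\\
&=(y+2u)V+E(N-u)-E(N+y+u).
\end{split}
\end{equation}
Let $\Delta=y/\log y$. We claim that the mean of $\lvert E(t)\rvert$ over any interval of length $\Delta$ is $O(y)$. Take $H=\lceil(\log y)^6\rceil$, and let
\[
\psi_H(z)=-\sum_{h=1}^{H}\frac{\sin2\pi hz}{\pi h}.
\]
By Parseval's identity $\int_0^1\lvert\psi-\psi_H\rvert\le H^{-1/2}$. So for $n\le D^2$ the mean of $\lvert(\psi-\psi_H)(t/n)\rvert$ over an interval of length $\Delta$ is at most
\[
(1+n/\Delta)H^{-1/2}\ll1/\log y.
\]
Replacing $\psi$ by $\psi_H$ in $E(t)$ thus introduces an error whose mean is $O(D^2/\log y)=O(y)$. After this replacement, Lemma~\ref{lem:remainder} applied to each $\pm ht$ bounds the sum by $O(y(\log y)^{-\kappa/2}\log H)=O(y)$. This proves the claim.

We now average \eqref{eqn:selberg} over $0\le u\le\Delta$. Using \eqref{eqn:graham} and the claim, we find that $S(\log D)^2\le y\log D+O(y)$. Therefore
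\[
S\le\frac{y}{\log D+O(1)}=\frac{2y}{\log y+(\kappa/2)\log\log y+O(1)},
\]
and Theorem~\ref{thm:sieve} holds with $\eta=\kappa/5$.

\end{document}
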